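\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thrm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\mathbf t}
\newcommand{\fn}{\mathbf n}
\newcommand{\fk}{\mathbf k}
\newcommand{\mc}{\mathcal}
\newcommand{\sT}{\mathsf T}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\BS}{\mathrm{BS}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Transport and stretching of viscous vortex filaments\\ at large Reynolds number}
\author{Claude}
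\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $3d$ Navier--Stokes equations when the initial vorticity is the sum of a smooth background and a vortex filament of circulation $\Gamma$, carried by an arbitrary closed analytic curve that does not meet the background. First, if the Reynolds number $\Gamma/\nu$ is large and at most a small power of $1/\nu$, we construct a smooth solution on any time interval on which the background Euler flow is smooth. The filament is carried, bent and stretched by an amount of order one. Its core is the one predicted by Burgers, Lundgren and Moffatt--Kida--Ohkitani, and the first correction to its motion is the binormal law of Da Rios. Second, with no upper bound on the Reynolds number, every Leray continuation transports the filament with the background flow provided $\Gamma\log(1/\nu)\to0$. No symmetry is assumed and no force is applied.
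\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{Vortex filaments in an ambient flow}

We write the Navier--Stokes equations on $\R^3$ with viscosity $\nu$ as
\begin{equation}\label{NS}\tag{NS}
\partial_t\omega+u\cdot\nabla\omega-\omega\cdot\nabla u=\nu\Delta\omega,\qquad u=\BS[\omega]:=(-\Delta)^{-1}\nabla\times\omega,
\end{equation}
and take the initial data
\begin{equation}\label{data}
\omega(0)=\omega_0^E+\Gamma\delta_{\gamma_0}.
\end{equation}
Here $\omega^E_0$ is a smooth background vorticity, $\gamma_0$ is a closed oriented curve, and $\langle\delta_{\gamma_0},\psi\rangle=\int_{\gamma_0}\psi$ is the line integral of the vector field $\psi$. The Reynolds number of the filament is
\[
\alpha=\Gamma/\nu .
\]

Classical vortex dynamics makes three predictions about this problem.
\begin{itemize}
\item[(H)] The filament is carried by the ambient flow (Helmholtz).
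\item[(B)] Its core is Gaussian, with a radius set by the competition between diffusion and stretching (Burgers \cite{Bu}, Lundgren \cite{Lu}). When $\alpha$ is large, the transverse strain deforms the core only at order $1/\alpha$ (Moffatt, Kida and Ohkitani \cite{MKO}).
\item[(D)] Relative to the ambient flow, the filament moves along its binormal, with speed $\frac{\Gamma}{4\pi}\log\frac1{\sqrt{\nu t}}$ times its curvature (Da Rios \cite{DR}).
\end{itemize}
Callegari and Ting \cite{CT} derived such laws by formal matched asymptotics. Together they form the usual model for the thin vortices seen in turbulent flows. We prove all three for curves without symmetry, over times in which the curve is deformed by an amount of order one, in a range where $\alpha\to\infty$.

\subsection{Scales}

The core has radius of order $\sqrt{\nu t}$ and turns about $\alpha$ times whenever $t$ doubles. An energy estimate between times $t'<t$ therefore loses a factor $(t/t')^{C\alpha}$. In two dimensions, weighted estimates for the vorticity avoid this loss. They do not apply to three-dimensional perturbations whose wavelength along the filament is comparable to the core radius. This is the main difficulty at large $\alpha$.

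A second parameter is the self-induced speed $\Gamma\log(1/\nu)$. Prediction (H) can describe the leading-order motion only if this speed is small.

\subsection{Planar and symmetric flows}

In $2d$, Gallay \cite{Ga} proved that viscous vortices follow the point vortex system as $\nu\to0$. Nguyen and Nguyen \cite{NN} added a smooth background (see \cite{Ng} for long times). Donati and Gallay \cite{DG} described a vortex in an external flow, including its deformation by the strain; this is the closest planar analogue of our first theorem.

In $3d$, a straight vortex in a steady linear strain is well understood \cite{GW2,GM}. Gallay and \v Sver\'ak \cite{GS} justified the Kelvin--Saffman law for axisymmetric rings at large Reynolds number.

\subsection{Filaments without symmetry}

Giga and Miyakawa \cite{GiM} solved \eqref{NS} for filament data when $\alpha$ is small. Bedrossian, Germain and Harrop-Griffiths \cite{BGH} removed the smallness assumption, and their work is our starting point. For a closed curve their solution is local in time, and is a small perturbation of a Gaussian vortex centered on the \emph{initial} curve. They leave the dynamics of the filament as an open problem.

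For small $\alpha$, Fontelos and Vega \cite{FV} showed that the vortex is centered on a curve moving by the binormal flow. Fontelos, Ispizua and Vega \cite{FIV} extended this to open curves and to Hasimoto solitons. For the Euler equations, Jerrard and Seis \cite{JS} derived the binormal flow assuming that the vorticity remains concentrated. We know of no earlier result that follows a viscous filament of general shape and large Reynolds number through a deformation of order one.

\subsection{A sketch of the results}

Let $u^E$ be a smooth Euler flow on $[0,T]$ with compactly supported vorticity $\omega^E$. Let $\gamma_0$ be an analytic embedded closed curve disjoint from $\supp\omega_0^E$. Write $\gamma(t,s)$ for its image under the flow of $u^E$, and $\ell=|\partial_s\gamma|$.

\begin{thrm}[Simplified statement]
There is an absolute constant $\theta>0$ such that, if $1\ll\alpha\le(\nu T)^{-\theta}$, then \eqref{NS}, \eqref{data} has a solution which is smooth on $(0,T]$. Up to a relative error $O(1/\alpha)$ in $L^2$,
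\[
\omega-\omega^E=\frac{\Gamma}{4\pi a^2}e^{-d^2/4a^2}\,\ft,\qquad a(t,s)^2=\frac{\nu}{\ell(t,s)}\int_0^t\ell(t',s)\,dt',
\]
where $d$ is the distance to $\gamma(t)$ and $\ft$ is its unit tangent. The first correction to the position of the filament is given by \textup{(D)}.
\end{thrm}

\begin{thrm}[Simplified statement]
Let $\alpha\gg1$, with no upper bound, and let $\nu\to0$ with $\Gamma\log(1/\nu)\to0$. Then a smooth solution exists for a short time, and each of its Leray continuations satisfies $\Gamma^{-1}\omega(t)\rightharpoonup\delta_{\gamma(t)}$ outside $\supp\omega^E(t)$, for all $t\le T$.
\end{thrm}

These results stop short of the vortex filament conjecture itself. That is the regime $\Gamma\log(1/\nu)\approx1$, in which self-induction alone moves the curve by an amount of order one. We do not settle it: here the deformation of order one comes from the ambient flow, and self-induction is a correction. Also, $\theta$ is small and we have not tried to optimize it.

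\subsection*{Notations and conventions}

The physical variable is $x\in\R^3$, $\bP$ is the Leray projector, and $(\nabla u)_{ij}=\partial_ju_i$. For $\xi\in\R^2$ we write $r=|\xi|$, $\jx=(1+r^2)^{1/2}$ and $\xi^\perp=(-\xi_2,\xi_1)$, and $\vartheta$ is the polar angle. On functions of $(\xi,s)$, the operators $\nabla$, $\Delta$, $\Div$ and $\curl=\nabla^\perp\cdot$ act in $\xi$ only. We set $U[w]=\nabla^\perp\Delta^{-1}w$ and
\begin{gather*}
G=\tfrac1{4\pi}e^{-r^2/4},\qquad g=U[G]=\Omega(r)\xi^\perp,\qquad \Omega=\frac{1-e^{-r^2/4}}{2\pi r^2},\\
\mc L=\Delta+\tfrac12\xi\cdot\nabla+1,\qquad \Lambda w=g\cdot\nabla w+U[w]\cdot\nabla G .
\end{gather*}
We fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(r/R)$. Throughout,
\[
\eps=\eps(t)=\sqrt{\nu t}.
\]
The constants $c$, $C$ and those implicit in $\lesssim$ may depend on $(u^E,\gamma_0,T)$, but not on $\nu$, $\alpha$ or $t$. The symbol $o(1)$ refers to $\alpha\to\infty$.

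\section{Statement of results and outline of the proof}

\subsection{The ambient flow and the material curve}\label{sec:setting}

Let $u^E\in\bigcap_kC([0,T];H^k(\R^3))$ solve the Euler equations, with $\omega^E_0$ compactly supported. We allow $u^E=0$. Let $\gamma_0\colon\T\to\R^3$, where $\T=\R/2\pi\mathbb Z$, be a real analytic embedding whose image does not meet $\supp\omega_0^E$. Define $\gamma$ by $\partial_t\gamma=u^E(t,\gamma)$, $\gamma(0)=\gamma_0$, and put
\[
\ell=|\partial_s\gamma|,\qquad\ft=\ell^{-1}\partial_s\gamma,\qquad\fk=\ell^{-1}\partial_s\ft,\qquad d=\operatorname{dist}(x,\gamma(t)).
\]
Thus $\ft\times\fk$ is the curvature times the binormal. Fix $d_0>0$ such that, for all $t\le T$, the set $\{d\le4d_0\}$ is a regular tubular neighborhood of $\gamma(t)$ disjoint from $\supp\omega^E(t)$.

At $t=0$, complete $\ft$ to an analytic, positively oriented orthonormal frame $(\fn_1,\fn_2,\ft)$. Extend it in time by $\partial_t\fn_j=-(\fn_j\cdot\partial_t\ft)\ft$, and write $\fn\xi=\xi_1\fn_1+\xi_2\fn_2$. The core radius and the moving coordinates are
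\begin{equation}\label{coords}
a^2=\frac\nu\ell\int_0^t\ell\,dt',\qquad\Phi(t,\xi,s)=\gamma+a\,\fn\xi .
\end{equation}
The matrix $\Sigma=\fn^T\nabla u^E(t,\gamma)\,\fn$ is symmetric, with trace $-\partial_t\ell/\ell$. Let $\Sigma^\circ$ be its traceless part, and set
\[
\mu=\frac{\eps^2}{a^2}=1+O(t),\qquad M=\frac t\mu\Sigma^\circ=O(t).
\]
Finally, let $\Theta_1=\Upsilon(r)\,M\xi\cdot\xi^\perp$ be the solution with Gaussian decay of
\begin{equation}\label{Theta1}
\Lambda\Theta_1=-M\xi\cdot\nabla G
\end{equation}
(see Section~\ref{sec:profile}). The function $\Upsilon$ is universal, and $\Theta_1$ is the correction found in \cite{MKO}.

\subsection{The structure of the core}

Define vector fields $\bar\omega$ and $\bar u$, supported in $\{d\le2d_0\}$, by
\[
\bar\omega\circ\Phi=\chi(d/d_0)\,a^{-2}\big(G+\alpha^{-1}\Theta_1\big)\ft,\qquad\bar u\circ\Phi=\chi(d/d_0)\,a^{-1}\fn g .
\]
For small $\eps$ we have $\|\bar\omega\|_{L^2}\approx\eps^{-1}$ and $\|\bar u\|_{L^2}^2\approx\log(1/\eps)$.

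\begin{thrm}[Core structure]\label{thm:core}
There is an absolute constant $\theta>0$ with the following property. Given $(u^E,\gamma_0,T)$ as above, there exist $\alpha_0$ and $C$ such that, for $0<\nu\le1$, $\alpha=\Gamma/\nu\ge\alpha_0$ and
\[
T_*=\min\{T,\ \nu^{-1}\alpha^{-1/\theta}\},
\]
the following holds.
\begin{itemize}
\item[(i)] (Existence) There is a solution $u\in C((0,T_*];H^1)$ of \eqref{NS}, smooth for $t>0$, whose vorticity converges to \eqref{data} in the sense of distributions as $t\to0$.
\item[(ii)] (Profile) For $0<t\le T_*$,
\[
\|\omega-\omega^E-\Gamma\bar\omega\|_{L^2}\le C\,\frac{\log\alpha}{\alpha^2}\,\|\Gamma\bar\omega\|_{L^2}.
\]
\item[(iii)] (Confinement) For $0<t\le T_*$, $\ \|\omega\|_{L^2(\eps^{1/2}\le d\le2d_0)}\le\exp(-\eps^{-\theta})$.
\item[(iv)] (Velocity) For $0<t\le T_*$, $\ \|u-u^E-\Gamma\bar u\|_{L^2}\le C\Gamma$.
\end{itemize}
In particular, $T_*=T$ whenever $\alpha_0\le\alpha\le(\nu T)^{-\theta}$.
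\end{thrm}

\begin{rem}
By (ii), the filament dissipates energy at the rate
\[
\nu\int_{d\le d_0}|\omega|^2\,dx=\big(1+O(\alpha^{-1})\big)\frac{\Gamma^2}{8\pi}\int_\T\frac{\ell(t,s)^2}{\int_0^t\ell(t',s)\,dt'}\,ds .
\]
The leading term depends on the history of stretching but not on $\nu$. Where the stretching rate is a constant $S>0$, we have $a^2=\nu S^{-1}(1-e^{-St})$, which approaches the value for the Burgers vortex.
\end{rem}

\begin{rem}
We do not discuss uniqueness for the singular data \eqref{data}. Conditional uniqueness results are given in \cite{BGH}.
\end{rem}

\subsection{The motion of the filament}

Let $Y(t,s)$ solve
\[
\partial_tY=\nabla u^E(t,\gamma)Y+\ft\times\fk,\qquad Y(0)=0,
\]
and set $\gamma^\nu=\gamma+\frac{\Gamma}{8\pi}\log(1/\nu)\,Y$. To first order, this is the curve which moves by (H) and (D) together.

\begin{thrm}[Local induction]\label{thm:LIA}
Let $\alpha_0\le\alpha\le(\nu T)^{-\theta}$, $t\in(0,T]$ and $\psi\in C_c^\infty(\R^3\setminus\supp\omega^E(t);\R^3)$. Then
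\[
\Big|\frac1\Gamma\int\omega(t)\cdot\psi\,dx-\int_{\gamma^\nu(t)}\psi\Big|\le C_\psi\,\Gamma\sqrt{\log(1/\nu)} .
\]
\end{thrm}

\begin{thrm}[Arbitrarily large Reynolds number]\label{thm:H}
Let $0<\nu\le1$ and $\alpha\ge\alpha_0$. Continue the solution of Theorem~\ref{thm:core} to $[T_*,T]$ by any Leray--Hopf solution. Then, for $t$ and $\psi$ as in Theorem~\ref{thm:LIA},
\begin{align}
\|u(t)-u^E(t)\|_{L^2}^2&\lesssim\Gamma^2\log\Big(\alpha+\frac1{\nu t}\Big),\label{energy}\\
\Big|\frac1\Gamma\langle\omega(t),\psi\rangle-\int_{\gamma(t)}\psi\Big|&\lesssim\Gamma t\log\Big(\alpha+\frac1{\nu t}\Big)\|\psi\|_{C^2\cap H^3}.\label{helm}
\end{align}
\end{thrm}

\begin{rem}
Theorem~\ref{thm:LIA} shows that the rate in \eqref{helm} is attained. The condition $\Gamma\log(1/\nu)\to0$ is also the natural limit of (H), since the vortex ring of \cite{GS} travels a distance of order one when $\Gamma\log(1/\nu)\approx1$.

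Taking $\psi=\chi(d/\varrho)\ft$ in \eqref{helm} shows that, on average along the curve, the circulation stays in a tube of radius $\varrho$ as soon as $\varrho^2\gg\Gamma\log(1/\nu)$.
\end{rem}

\subsection{Outline of the proof}

We do not prove that the core is stable to short waves. We accept the exponential loss in the energy estimate, and beat it with an approximate solution whose error is smaller still. Analyticity makes this possible, as it does for boundary layers \cite{SC}. There are three steps.

\emph{Reduction to cross-sections} (Section~\ref{sec:eq}). As in \cite{BGH,NN}, we split the vorticity into a core and a background. We write the core vorticity as the curl of a localized potential, a version of the impulse variable \cite{Os}. The potential can be truncated freely without violating the divergence constraint. In the coordinates \eqref{coords}, the equations become a family of $2d$ problems indexed by $s$, plus terms of size $\eps^{1/2}$ which lose derivatives in $s$ and powers of $|\xi|$.

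\emph{The $2d$ problem} (Section~\ref{sec:2d}). In each cross-section we find a vortex in a time-dependent strain that is not small. We invert the linearized operator, starting from $t=0$, with a loss that is only polynomial in $\alpha$. This uses the skew-symmetry of $\Lambda$ \cite{GW1} and a truncated Gaussian weight as in \cite{Ga}. In the spirit of \cite{GS,DG}, the weight is corrected to follow the deformed streamlines.

\emph{Truncation} (Sections~\ref{sec:fixed} and~\ref{sec:exact}). In the small terms we cut off $|\xi|\gtrsim R$ and $s$-frequencies $\gtrsim R^3$, where $R$ is a small power of $1/\eps$. The truncated system is solved by a contraction in exponentially weighted analytic norms. As in averaging theory \cite{Ne}, the truncation error is then exponentially small, here of size $\exp(-R^{3/4})$. It vanishes to infinite order at $t=0$, and it absorbs the loss in the energy estimate.

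Theorems~\ref{thm:LIA} and~\ref{thm:H} are deduced from Theorem~\ref{thm:core}(iv) in Section~\ref{sec:motion}. As in \cite{JS}, the binormal term comes from the quadratic term in the weak formulation.

\section{The equations in moving self-similar variables}\label{sec:eq}

\subsection{Parameters and norms}

Let $\rho>0$ be a small absolute constant. Set $\theta=\rho/20$ and
\[
R=R(t)=\eps^{-\rho},\qquad R_*=R(T_*),\qquad\sigma=R_*^{-2},\qquad\beta=\alpha^{-2}e^{-C_1t},\qquad L=4\sqrt{\log\alpha},
\]
where $C_1$ is fixed in \eqref{radial} below. We always assume that $0<t\le T_*$ and that $\alpha_0$ is large. Then
\begin{equation}\label{params}
R\ge R_*\ge\alpha^{10},\qquad tR\le TR_*,\qquad\beta R\ge R^{3/4},\qquad\sigma R^3\ge R,\qquad\min\{t,\nu\}\gtrsim\eps^2 .
\end{equation}
The letter $K$ denotes absolute exponents, \emph{independent of $\rho$}, which may change from line to line. Only finitely many occur, and we choose $\rho$ so that $R^K\le\eps^{-1/8}$ for each of them.

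Since $u^E$ is harmonic in $\{d<4d_0\}$, it extends holomorphically to a fixed complex neighborhood of the curve, and so do its time derivatives. Solving the defining ODEs for complex $s$, we see that $\gamma,\ell,\ft,\fn,a/\eps,\mu,M$ extend holomorphically to a fixed strip around $\T$, smoothly in $t\in[0,T]$. This strip contains $|\Im s|\le2\sigma$, where moreover $\Re\mu\ge c$.

We use two weights in $\xi$. The first is $e^{2\beta\jx}$. The second is
\[
p=e^{\varphi_1(r)+2\beta\jx},\qquad\varphi_1(0)=0,\qquad\varphi_1'=\chi_L\frac r2+(1-\chi_L)\frac{2m}r,\qquad m=100 .
\]
It satisfies
\begin{equation}\label{pbounds}
\jx^{2m}e^{2\beta\jx}\lesssim p\lesssim\min\big\{G^{-1},\ \alpha^{16}\jx^{2m}e^{2\beta\jx}\big\},\qquad p\ge\alpha^4(r/L)^{2m}\ \text{ for }r\ge L .
\end{equation}
Let $H^j_\beta$ and $H^j_p$ be the Sobolev spaces for the measures $e^{2\beta\jx}d\xi$ and $p\,d\xi$, written $L^2_\beta$ and $L^2_p$ when $j=0$. If $X$ is one of these spaces, $\mc HX$ is the Hardy space of periodic $X$-valued holomorphic functions on $|\Im s|<\sigma$, with
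\[
\|f\|_{\mc HX}^2=\sum_\pm\int_\T\|f(\cdot,s\pm i\sigma)\|_X^2\,ds\approx\sum_{k\in\mathbb Z}e^{2\sigma|k|}\|f_k\|_X^2 ,
\]
where $f_k$ are the Fourier coefficients in $s$.

Our unknown is $W=(A,B,Z)$. The components $A\in\mathbb C^2$ and $B\in\mathbb C$ are functions of $(t,\xi,s)$, real for real $s$. The component $Z$ is a real divergence-free field on $\R^3$. For such $W$, and for sources $F=(F_A,F_B,F_Z)$, we set at each time
\begin{align*}
\|F\|_0&=\|(F_A,F_B)\|_{\mc HL^2_p}+\|F_Z\|_{H^2},\\
\|W\|_1&=\|(A,B)\|_{\mc HH^1_\beta}+\|Z\|_{H^2},\\
\|W\|_2&=\|W\|_1+\|(A,B)\|_{\mc HH^2_\beta}+\|\jx^{-1}t\partial_t(A,B)\|_{\mc HL^2_\beta}+\eps\|Z\|_{H^3}.
\end{align*}

\subsection{The core and the background}

Define the truncation $\sT=\chi_R\,\chi(|D_s|/R^3)$. With $g_\infty=\xi^\perp/(2\pi r^2)$, put
\[
A_R=(1-\chi_R)(g_\infty-g),\qquad\widehat W=(\widehat A,\widehat B)=(A_R+\sT A,\ \sT B).
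\]
The potential $\mathsf A=(g+\widehat A,\ \eps^{-1/2}\widehat B)$ equals $(g_\infty,0)$ for $r\ge2R$. Its curl in the variables $(\xi,s)$ is
\[
\eta=(\eta^h,\widehat\Theta),\qquad\eta^h=\partial_s\widehat A^\perp-\eps^{-1/2}\nabla^\perp\widehat B,\qquad\widehat\Theta=G+\curl\widehat A .
\]
It is supported in $r\le2R$, and $\int\widehat\Theta\,d\xi=1$. Let $D\Phi$ be the Jacobian matrix of $\Phi$ in $(\xi,s)$. Its determinant is $J=a^2\ell h$, where $h=1-a\,\fk\cdot\fn\xi$. The \emph{core} vorticity and velocity are
\[
\omega^c\circ\Phi=\Gamma J^{-1}D\Phi\,\eta,\qquad u^c=\BS[\omega^c].
\]
The field $\omega^c$ is divergence-free and supported in $\{d<\eps^{1/2}\}$.

The \emph{background} velocity is $u^b=u^E+z$, where $z=\eps^{3/2}Z$, and its vorticity is $\omega^b$. With $\chi_b=1-\chi(d/d_0)$, we require
\begin{equation}\label{bg}
\partial_tu^b+\bP\big(\omega^b\times(u^b+\chi_bu^c)\big)=\nu\Delta u^b .
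\end{equation}
This is equivalent to $\mc SZ=\eps^{1/2}\mc N_b(W)$, where
\begin{align*}
\mc SZ&=t\partial_tZ+\tfrac34Z+t\,\bP(u^E\cdot\nabla Z+Z\cdot\nabla u^E)-\eps^2\Delta Z,\\
\mc N_b(W)&=\bP\big[\Delta u^E+\nu^{-1}\chi_bu^c\times(\omega^E+\eps^{3/2}\nabla\times Z)-t\eps\,Z\cdot\nabla Z\big].
\end{align*}
The core will be advected by
\[
v=u^E+\tilde z+u^c,\qquad\tilde z=\BS[\chi_b\nabla\times z].
\]
The field $\tilde z$ is harmonic in $\{d<d_0\}$. Hence $\tilde z\circ\Phi$ is holomorphic in $s$, and it is $O(\eps^{3/2}\|Z\|_{H^2})$ for $r\le2R$.

\subsection{The equation for the core}

For a function $\Theta$ of $\xi$, let
\[
V_\Theta=\mu\alpha\,U[\Theta]-\tfrac12\xi+\chi_{2R}\big(\tfrac{1-\mu}2\xi+\mu M\xi\big).
\]
For $r\le2R$ this equals $\mu(\alpha U[\Theta]-\frac12\xi+M\xi)$. Let $\Pi=\int_r^\infty\Omega G\,r'dr'$, so that $\nabla\Pi=(gG)^\perp$. The two-dimensional part of the equations is
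\begin{equation}\label{F}
\mc F(A,B)=\begin{pmatrix}\mu\Delta(g+A)-(V_\Theta\Theta)^\perp+\mu\alpha\nabla(\chi_R\Pi)\\[2pt]\mu\Delta B-V_\Theta\cdot\nabla B+\frac14B\end{pmatrix},\qquad\Theta=G+\curl A .
\end{equation}
Here $s$ is only a parameter.

\begin{prop}\label{prop:eq}
There is a map $\mc N_c$, with values supported in $r\le2R$, such that
\[
\partial_tu^c+\bP(\omega^c\times v)-\nu\Delta u^c=\bP f^c,
\]
where $f^c$ is supported in $\Phi(\{r\le2R\})$ and is given by
\begin{equation}\label{fc}
\frac t\Gamma\operatorname{diag}(1,1,\eps^{1/2})\,D\Phi^T(f^c\circ\Phi)=t\partial_t\widehat W-\mc F(\widehat W)-\eps^{1/2}\mc N_c(W).
\end{equation}
The map $\mc N=(\mc N_c,\mc N_b)$ is the sum of a constant, a linear and a bilinear term, which satisfy
\begin{equation}\label{Nbounds}
\begin{gathered}
\|\mc N^{(0)}\|_0\lesssim R^K,\qquad\|\mc N^{(1)}W\|_0\lesssim R^K\|W\|_2,\\
\|\mc N^{(2)}(W,W')\|_0\lesssim R^K\big(\|W\|_1\|W'\|_2+\|W\|_2\|W'\|_1\big).
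\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Let $\varpi$ be the $2$-form associated with $\omega^c$, so that $\Phi^*\varpi=\Gamma\,d\mathsf A$. Put $V=D\Phi^{-1}(v\circ\Phi-\partial_t\Phi)$. Cartan's formula gives
\[
\Phi^*(\partial_t\varpi+d\iota_v\varpi)=(\partial_t+d\iota_V)\Phi^*\varpi .
\]
In the coordinates $(\xi,s)$, the Hodge star from $2$-forms to $1$-forms is the matrix $\mathsf m=J^{-1}D\Phi^TD\Phi$. The equation for $u^c$ therefore holds with
\begin{equation}\label{forms}
\Gamma^{-1}D\Phi^T(f^c\circ\Phi)=\partial_t\mathsf A-V\times\eta+\nu\,\mathsf m\,\nabla_{\xi,s}\times(\mathsf m\eta)-\nabla_{\xi,s}\phi
\end{equation}
for any $\phi$ supported in $r\le2R$. We choose $t\phi=\mu(\Div\widehat A+\alpha\chi_R\Pi)$, and expand each term for $r\le2R$ and $|\Im s|\le\sigma$.

\emph{Advection.} Let $\mc B$ denote any quantity which is holomorphic in $s$, affine in $W$, and bounded in $L^\infty_{\xi,s}$ by $CR^K(1+\|W\|_2)$. By Bernstein's inequality in $s$ and the bound $\|U[w]\|_{L^\infty}\lesssim\|w\|_{L^{4/3}\cap L^4}$, the field $V_{\widehat\Theta}$ is such a quantity. Lemma~\ref{lem:BS} gives
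\[
u^c\circ\Phi=\Gamma a^{-1}\big(\fn U[\widehat\Theta]+\eps^{1/2}\mc B\big).
\]
Put $e=v\circ\Phi-\partial_t\Phi$. Taylor expansion of $u^E$ about $\gamma$ gives
\[
e=u^c\circ\Phi+a(\nabla u^E\fn\xi-\partial_t\fn\,\xi)-\partial_ta\,\fn\xi+\eps^{3/2}\mc B .
\]
The components of $V=(V^h,V^3)$ are
\[
V^3=\frac{\ft\cdot e}{\ell h},\qquad V^h=\frac1a\,\fn^T(e-V^3\partial_s\Phi).
\]
We have $\fn^T\partial_s\Phi=O(\eps r)$, $\fn^T\partial_t\fn=0$ and $t\Gamma=\alpha\eps^2$. By \eqref{coords} we also have
\[
\frac{\partial_ta}a+\frac{\partial_t\ell}{2\ell}=\frac\nu{2a^2}.
\]
It follows that $tV^h=V_{\widehat\Theta}+\eps^{1/2}\mc B$ and $tV^3=\eps\mc B$. We insert these in
\[
V\times\eta=\Big(-(V^h\widehat\Theta)^\perp+V^3(\eta^h)^\perp,\ \ V^h\cdot(\partial_s\widehat A-\eps^{-1/2}\nabla\widehat B)\Big).
\]
After multiplication by $t\operatorname{diag}(1,1,\eps^{1/2})$, this produces the advection terms in \eqref{F}. Each remaining term is $\eps^{1/2}\mc B$ times one of $\widehat\Theta$, $\partial_s\widehat A$, $\nabla\widehat B$.

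\emph{Viscosity.} In this paragraph, $O(\eps^j)$ is a holomorphic coefficient, independent of $W$, which is bounded together with its first derivatives by $CR^K\eps^j$. We write $[f]$ for $f$ and its first derivatives in $(\xi,s)$. Then
\[
\mathsf m=\begin{pmatrix}\ell^{-1}I+O(\eps)&O(1)\\O(1)&\ell a^{-2}+O(\eps^{-1})\end{pmatrix},
\]
and multiplying out gives
\[
\eps^2\,\mathsf m\,\nabla_{\xi,s}\times(\mathsf m\eta)=\begin{pmatrix}-\mu\nabla^\perp\widehat\Theta+O(\eps)[\widehat\Theta]+O(\eps^2)[\eta^h]\\[2pt]\mu\curl\eta^h+O(1)[\widehat\Theta]+O(\eps)[\eta^h]\end{pmatrix}.
\]
Now
\[
\nabla^\perp\widehat\Theta+\nabla\Div\widehat A=\Delta(g+\widehat A),\qquad\curl\eta^h=\partial_s\Div\widehat A-\eps^{-1/2}\Delta\widehat B .
\]
These give the Laplacians in \eqref{F}. The term $\frac14B$ comes from differentiating $\eps^{-1/2}$ in time. All other terms, including $\eps^{1/2}t\partial_s\phi$, carry a factor $\eps^{1/2}$. This proves \eqref{fc}.

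\emph{Bounds.} The terms in $\mc N_c$ contain at most two $\xi$-derivatives of $(\widehat A,\widehat B)$, and at most one when they are multiplied by $\mc B$. Each $s$-derivative costs a factor $R^3$. On their support, $p\lesssim R^Ke^{2\beta\jx}$ by \eqref{pbounds}. This gives \eqref{Nbounds} for $\mc N_c$. For $\mc N_b$, we use that $H^2(\R^3)$ is an algebra and that, by separation of supports,
\[
\nu^{-1}\|\chi_bu^c\|_{W^{2,\infty}}\lesssim\nu^{-1}\|\omega^c\|_{L^1}\lesssim R^K(1+\|W\|_1).\qedhere
\]
\end{proof}

\section{Estimates for the two-dimensional problem}\label{sec:2d}

\subsection{Statement of the estimates}

\begin{prop}\label{prop:base}
There is a function $A^0$, holomorphic in $|\Im s|<2\sigma$, such that $t\partial_t(A^0,0)=\mc F(A^0,0)$ and $W^0=(A^0,0,0)$ satisfies
\[
\sup_t\|W^0\|_1^2+\int_0^{T_*}\|W^0\|_2^2\,\frac{dt}t\lesssim1 .
\]
For real $s$, the profile $\Theta^0=G+\curl A^0$ satisfies
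\begin{equation}\label{Theta0}
\|\Theta^0-G-\alpha^{-1}\Theta_1\|_{L^2_p}\lesssim\alpha^{-2}\log\alpha,\qquad\|U[\Theta^0]\|_{L^\infty}\lesssim1 .
\end{equation}
\end{prop}

Let $\mc DW=\big(t\partial_t(A,B)-\mc F'(A^0,0)(A,B),\ \mc SZ\big)$ be the linearized operator, and define
\[
\|W\|_{\mc Y}^2=\sup_t\eps^{-1/2}\|W\|_1^2+\int_0^{T_*}\eps^{-1/2}\|W\|_2^2\,\frac{dt}t,\qquad\|F\|_{\mc Y'}^2=\int_0^{T_*}\eps^{-1/2}\|F\|_0^2\,\frac{dt}t .
\]

\begin{prop}\label{prop:lin}
The operator $\mc D$ has a linear right inverse satisfying $\|\mc D^{-1}F\|_{\mc Y}\lesssim\alpha^2\|F\|_{\mc Y'}$.
\end{prop}

We use the following form of Gronwall's inequality several times. Suppose that nonnegative functions satisfy
\begin{equation}\label{gron}
t\partial_tE+cD\le\big(\tfrac18+\lambda(t)\big)E+S,\qquad\int_0^{T_*}\lambda\,\frac{dt}t\lesssim1,\qquad E=O(t^{1/4})\text{ as }t\to0 .
\end{equation}
Then
\begin{equation}\label{gron2}
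\sup_tt^{-1/4}E+\int_0^{T_*}t^{-1/4}(E+D)\,\frac{dt}t\lesssim\int_0^{T_*}t^{-1/4}S\,\frac{dt}t .
\end{equation}
The weight $t^{-1/4}$ is a constant multiple of $\eps^{-1/2}$.

Each linear parabolic equation below is solved from a time $t_0>0$ with zero data, after which we let $t_0\to0$. The estimate \eqref{gron2} gives convergence, and also uniqueness among solutions with $E=O(t^{1/4})$. The coefficients are holomorphic in $s$, and the only unbounded one, $-\frac12\xi$, does not depend on $s$. So the solution operators are holomorphic in $s$.

\subsection{An approximate profile}\label{sec:profile}

The curl of the equation for $A$ is
\begin{equation}\label{2d}
t\partial_t\Theta+\Div(V_\Theta\Theta)=\mu\Delta\Theta .
\end{equation}
For $r\le2R$ this reads $\mu^{-1}t\partial_t\Theta+(\alpha U[\Theta]+M\xi)\cdot\nabla\Theta=\mc L\Theta$.

Let $\mc Z$ be the space of smooth functions $w$ such that $w/G$ and all its derivatives grow at most polynomially. We use the following fact from \cite{Ga} (see also \cite{GW2}): if $F\in\mc Z$ is a radial function times $e^{in\vartheta}$ with $|n|\ge2$, then $\Lambda w=F$ has a unique solution $w\in\mc Z$ of the same form. Indeed, with $\Delta\Psi=w$ the equation is $in(\Omega\Delta\Psi+\frac12G\Psi)=F$, which is coercive because $\sup r^2G/(2\Omega)<4$.

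This defines $\Theta_1$ in \eqref{Theta1}. We define $\Theta_2$ by
\[
\Lambda\Theta_2=-\mu^{-1}t\partial_t\Theta_1+\mc L\Theta_1-(U[\Theta_1]+M\xi)\cdot\nabla\Theta_1 .
\]
To see that this is solvable, put $q=M\xi\cdot\xi^\perp$. Both $\Theta_1$ and the stream function of $U[\Theta_1]+M\xi$ are radial multiples of $q$. Hence the last term is a radial multiple of $q\,\partial_\vartheta q$, and the right-hand side contains only the modes $|n|=2$ and $|n|=4$.

Each $\Theta_j$ is a finite sum of fixed elements of $\mc Z$. The coefficients are holomorphic in $s$, smooth in $t$ and $O(t)$. Therefore
\[
\bar\Theta=G+\alpha^{-1}\Theta_1+\alpha^{-2}\Theta_2
\]
solves \eqref{2d} up to an error $\mc R$ with
\begin{equation}\label{res2d}
\|\mc R\|_{L^2_p}\lesssim t\alpha^{-2}.
\end{equation}
The cutoff $\chi_{2R}$ contributes only $O(te^{-R^2/4})$ to this bound.

For real $s$ we have
\begin{equation}\label{Vbar}
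V_{\bar\Theta}=\mu\big(\alpha g-\tfrac12\xi+M\xi\big)+V',\qquad|V'|\lesssim t\big(\jx^{-1}+r1_{r\ge2R}\big),\qquad|\Div V'|\lesssim t .
\end{equation}
Since $g\cdot\xi=0$, we can fix $C_1$ so that $V_{\bar\Theta}\cdot\xi\le C_1t\jx^2$. With this choice,
\begin{equation}\label{radial}
(t\partial_t+V_{\bar\Theta}\cdot\nabla)(\beta\jx)\le0 .
\end{equation}

\subsection{A weighted energy estimate}

The linearization of \eqref{2d} at $\bar\Theta$ is
\[
\mc Pw=t\partial_tw-\mu\Delta w+\Div\big(V_{\bar\Theta}w+\mu\alpha\,U[w]\bar\Theta\big).
\]
For fixed $s$, define
\[
\|w\|_{\mc X}^2=\sup_tt^{-1/4}\|w\|_{L^2_p}^2+\int_0^{T_*}t^{-1/4}\|w\|_{H^1_p}^2\frac{dt}t,\qquad\|F\|_{\mc X'}^2=\int_0^{T_*}t^{-1/4}\|F\|_{L^2_p}^2\frac{dt}t .
\]

\begin{lem}\label{lem:energy}
Uniformly for $|\Im s|\le2\sigma$, the solution of $\mc Pw=F_0+\Div F$ satisfies
\[
\|w\|_{\mc X}\lesssim L^2\|(F_0,F)\|_{\mc X'} .
\]
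\end{lem}

\begin{proof}
Suppose first that $s$ is real; $w$ may be complex-valued. Let
\[
\varphi=\varphi_1+2\beta\jx+\alpha^{-1}\varphi_2,\qquad\varphi_2=\chi_L\frac{M\xi\cdot\xi^\perp}{4\Omega},\qquad f=e^{\varphi/2}w .
\]
The functions $\varphi_2$, $\nabla\varphi_2$ and $t\partial_t\varphi_2$ are $O(t\jx^4)$ and are supported in $r\le2L$. So $e^\varphi\approx p$ and $|\nabla\varphi|\lesssim L$. Writing $\|\cdot\|$ for the norm of $L^2(\R^2)$, integration by parts gives
\[
\tfrac12t\partial_t\|f\|^2+\mu\|\nabla f\|^2=\int Q|f|^2-\mu\alpha\Re\int e^\varphi\bar w\,U[w]\cdot\nabla\bar\Theta+\Re\int e^\varphi\bar w\,(F_0+\Div F),
\]
where
\[
Q=\tfrac\mu4|\nabla\varphi|^2+\tfrac12\big(t\partial_t\varphi+V_{\bar\Theta}\cdot\nabla\varphi-\Div V_{\bar\Theta}\big).
\]

\emph{The potential.} The strain acting on the Gaussian weight contributes to $Q$ the term
\[
\tfrac\mu2M\xi\cdot\nabla\varphi_1=\tfrac\mu4\chi_LM\xi\cdot\xi+O(t),
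\]
which can be as large as $\log\alpha$. Since $\partial_\vartheta(M\xi\cdot\xi^\perp)=-2M\xi\cdot\xi$, its main part is cancelled by
\[
\tfrac12\mu\alpha\,g\cdot\nabla(\alpha^{-1}\varphi_2)=-\tfrac\mu4\chi_LM\xi\cdot\xi .
\]
The other terms containing $\varphi_2$ are $O(L^5/\alpha)$. The terms containing $\beta$ are at most $o(1)$, by \eqref{radial}. By \eqref{Vbar}, $V'\cdot\nabla\varphi_1=O(t)$. Hence
\[
Q\le\mu\big(\tfrac12+\tfrac14\varphi_1'(\varphi_1'-r)\big)+Ct+o(1)\le\mu Q_0+Ct+o(1),\qquad Q_0=\tfrac12-\min\big\{\tfrac{r^2}{16},\tfrac m4\big\}.
\]
In the second step we used $2m/r\le\varphi_1'\le r/2$ for $r\ge L$.

Every bounded Lipschitz field $X$ satisfies $\|\nabla f\|^2\ge\int(\Div X-|X|^2)|f|^2$. Take $X=\frac14\xi\min\{1,20/r\}$. Then $\Div X-|X|^2$ equals $Q_0$ for $r<20$, and is at least $-25$ for $r>20$, where $Q_0=-\frac{49}2$. It follows that
\[
\int Q_0|f|^2\le\tfrac{49}{50}\|\nabla f\|^2+\tfrac1{50}\|f\|^2 .
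\]

\emph{The nonlocal term.} By \eqref{pbounds} and the Hardy--Littlewood--Sobolev inequality,
\[
\|U[w]\|_{L^4}+\|\jx^5w\|_{L^{4/3}}\lesssim\|f\| .
\]
The contribution of $\bar\Theta-G$ is therefore at most $Ct\|f\|^2$. The kernel $\xi\cdot(\xi-\xi')^\perp/|\xi-\xi'|^2$ is antisymmetric, so $\Re\int\bar w\,\xi\cdot U[w]=0$. The contribution of $G$ thus equals
\[
\frac{\mu\alpha}{8\pi}\Re\int\big(e^{\varphi-r^2/4}-1\big)\,\bar w\ \xi\cdot U[w].
\]
For $r\le L$ the factor in parentheses is $O\big((t\alpha^{-1}+\alpha^{-2})\jx^4\big)$. For $r\ge L$ it is bounded, and $\|rw\|_{L^{4/3}(r\ge L)}\lesssim\alpha^{-2}L^2\|f\|$ by \eqref{pbounds}. So the nonlocal term is at most $(Ct+o(1))\|f\|^2$.

\emph{The source.} After an integration by parts, it is at most $C\|(F_0,F)\|_{L^2_p}(\|\nabla f\|+L\|f\|)$. Since $\mu=1+O(t)$, we arrive at
\begin{equation}\label{mainineq}
t\partial_t\|f\|^2+c\|\nabla f\|^2\le\big(\tfrac1{10}+Ct\big)\|f\|^2+CL^2\|(F_0,F)\|_{L^2_p}^2 .
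\end{equation}

\emph{Complex $s$.} We use the weight belonging to $\Re s$. The operators $\mc P$ at $s$ and at $\Re s$ differ by a term $\Div F'$ with
\[
\|F'\|_{L^2_p}\lesssim\sigma\,tR\,\|w\|_{H^1_p}\lesssim R_*^{-1}\|w\|_{H^1_p} .
\]
Since $\|w\|_{H^1_p}\lesssim\|\nabla f\|+L\|f\|$, this term is absorbed in \eqref{mainineq} if we decrease $c$ and replace $\frac1{10}$ by $\frac18$. The lemma now follows from \eqref{gron2}.
\end{proof}

We record two more estimates. H\"older's inequality and Sobolev embedding give
\begin{equation}\label{bil}
\|U[w_1]w_2\|_{L^2_p}+\|U[w_2]w_1\|_{L^2_p}\lesssim L\|w_1\|_{H^1_p}\|w_2\|_{L^2_p}.
\end{equation}
Also, since $\beta$ is small and decreasing and $\Re\mu\ge c$, solutions of $t\partial_tA-\mu\Delta A=S$ satisfy
\begin{equation}\label{heat}
t\partial_t\|A\|_{H^1_\beta}^2+c\|\nabla A\|_{H^1_\beta}^2\le\tfrac18\|A\|_{H^1_\beta}^2+C\|S\|_{L^2_\beta}^2 .
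\end{equation}

\subsection{Proof of Proposition~\ref{prop:base}}

The function $\Theta^0=\bar\Theta+w^0$ solves \eqref{2d} if
\[
\mc Pw^0=-\mc R-\mu\alpha\Div(U[w^0]w^0).
\]
By Lemma~\ref{lem:energy}, \eqref{res2d} and \eqref{bil}, this is a contraction on a ball of radius $CL^2\alpha^{-2}$ in $\mc X$, with constant $O(L^5/\alpha)$. We obtain a solution, holomorphic in $|\Im s|<2\sigma$, with
\begin{equation}\label{w0}
\|w^0\|_{\mc X}\lesssim\alpha^{-2}\log\alpha .
\end{equation}
This gives the first bound in \eqref{Theta0}.

For real $s$ the divergence of $V_{\Theta^0}$ is bounded, so \eqref{2d} gives $t\partial_t\|\Theta^0\|_{L^4}\lesssim\|\Theta^0\|_{L^4}$. By \eqref{w0}, every interval $[t/2,t]$ contains a time at which $\|\Theta^0\|_{H^1}\lesssim1$. Thus $\Theta^0$ is bounded in $L^{4/3}\cap L^4$, which gives the second bound in \eqref{Theta0}.

Define $A^0$ by
\[
t\partial_tA^0-\mu\Delta A^0=S:=\mu\nabla^\perp G-(V_{\Theta^0}\Theta^0)^\perp+\mu\alpha\nabla(\chi_R\Pi).
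\]
The leading terms of $S$ cancel, because $\nabla G=-\frac12\xi G$ and $\nabla\Pi=(gG)^\perp$. Using \eqref{bil}, and $\alpha e^{-R^2/8}\lesssim t$ for the cutoff, we are left with
\[
\|S\|_{L^2_\beta}\lesssim t+\alpha L\|w^0\|_{L^2_p}\big(1+\|w^0\|_{H^1_p}\big).
\]
The bounds on $W^0$ follow from \eqref{heat}, \eqref{gron2} and \eqref{w0}; the time derivative is estimated from the equation. Finally, $\curl A^0$ and $\Theta^0-G$ solve the same inhomogeneous heat equation and vanish in $L^2$ as $t\to0$, so they coincide.\qed

\subsection{Proof of Proposition~\ref{prop:lin}}

The three components of $\mc DW=F$ decouple. For $A$ and $B$ we work at fixed $s$ and then integrate over $\Im s=\pm\sigma$.

\emph{The component $A$.} With $w=\curl A$, the equation is
\begin{equation}\label{linA}
t\partial_tA-\mu\Delta A=F_A-\big(V_{\Theta^0}w+\mu\alpha\,U[w]\Theta^0\big)^\perp .
\end{equation}
We first solve its curl,
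\[
\mc Pw=\curl F_A-\mu\alpha\Div\big(U[w^0]w+U[w]w^0\big).
\]
By \eqref{bil} and \eqref{w0} the last term is a small perturbation. So Lemma~\ref{lem:energy} gives $\|w\|_{\mc X}\lesssim L^2\|F_A\|_{\mc X'}$. For this $w$, the right-hand side of \eqref{linA} is bounded in $L^2_\beta$ by
\[
C\|F_A\|_{L^2_p}+C\alpha L\|w\|_{L^2_p}\big(1+\|w^0\|_{H^1_p}\big).
\]
We solve \eqref{linA} for $A$ using \eqref{heat}, with a total loss of $\alpha L^3\le\alpha^2$. Uniqueness for the heat equation gives $\curl A=w$.

\emph{The component $B$.} The equation is
\[
t\partial_tB-\mu\Delta B+V_{\Theta^0}\cdot\nabla B-\tfrac14B=F_B .
\]
Write $V_{\Theta^0}=V_1+V_2$, where $V_1$ is the real field $V_{\bar\Theta}$ evaluated at $\Re s$. Then $\Div V_1=-1+O(t)$, $|\nabla V_1|\lesssim\alpha$, and
\[
\|V_2\|_{L^\infty}\lesssim\sigma tR+\alpha\|w^0\|_{H^1_p}.
\]
So $\lambda=C(t+\|V_2\|_{L^\infty}^2)$ satisfies the condition in \eqref{gron}. Using \eqref{radial}, the energy estimates for $B$ and $\nabla B$ are
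\begin{align*}
t\partial_t\|B\|_{L^2_\beta}^2+c\|\nabla B\|_{L^2_\beta}^2&\le\lambda\|B\|_{L^2_\beta}^2+C\|F_B\|_{L^2_\beta}^2,\\
t\partial_t\|\nabla B\|_{L^2_\beta}^2+c\|\nabla^2B\|_{L^2_\beta}^2&\le\lambda\|\nabla B\|_{L^2_\beta}^2+C\alpha\|\nabla B\|_{L^2_\beta}^2+C\|F_B\|_{L^2_\beta}^2 .
\end{align*}
In the second line we treat the term with the factor $\alpha$ as a source, controlled by the first line. Then \eqref{gron2} gives the required bounds, and the equation gives the bound on $\jx^{-1}t\partial_tB$.

\emph{The component $Z$.} The standard $H^2$ estimate is
\[
t\partial_t\|Z\|_{H^2}^2+2\eps^2\|\nabla Z\|_{H^2}^2\le Ct\|Z\|_{H^2}^2+\|F_Z\|_{H^2}^2,
\]
and we apply \eqref{gron2} once more.\qed

\section{Nonlinear estimates with curvature}\label{sec:fixed}

\subsection{The truncated system}

The quadratic part of $\mc F$ is
\[
\mc Q(A,B)=-\mu\alpha\big((U[w]w)^\perp,\ U[w]\cdot\nabla B\big),\qquad w=\curl A .
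\]
When $\sT$, $\mc F$ or $\mc Q$ is applied to a triple, it acts on the first two components. We look for $W=W^0+W^1$ with
\begin{equation}\label{trunc}
\mc DW^1=\big(\mc Q(\sT W^1),0\big)+\eps^{1/2}\mc N(W^0+W^1).
\end{equation}

\begin{lem}\label{lem:fixed}
Equation \eqref{trunc} has a solution with $\|W^1\|_{\mc Y}\le1$.
\end{lem}

\begin{proof}
Because of the truncation, $\mc Q(\sT\,\cdot)$ satisfies the bilinear bound in \eqref{Nbounds}. On the unit ball of $\mc Y$ we have $\|W^1\|_1\le\eps^{1/4}$, and the function
\begin{equation}\label{ndef}
\mathsf n(t)=\eps^{1/4}+\|W^0\|_2+\eps^{-1/4}\|W^1\|_2
\end{equation}
satisfies $\int_0^{T_*}\mathsf n^2\,dt/t\lesssim1$. Let $F$ and $\widetilde F$ be the right-hand sides of \eqref{trunc} for two elements $W^1$ and $\widetilde W^1$ of this ball. By \eqref{Nbounds},
\begin{align*}
\eps^{-1/4}\|F\|_0&\lesssim\eps^{1/4}R^K(1+\mathsf n),\\
\eps^{-1/4}\|F-\widetilde F\|_0&\lesssim\eps^{1/4}R^K\Big(\eps^{-1/4}\|W^1-\widetilde W^1\|_2+(\mathsf n+\widetilde{\mathsf n})\|W^1-\widetilde W^1\|_{\mc Y}\Big).
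\end{align*}
Now $\alpha^2\eps^{1/4}R^K\le\eps^{1/8}$. By Proposition~\ref{prop:lin}, the map $W^1\mapsto\mc D^{-1}F$ has size and Lipschitz constant $O(\eps(T_*)^{1/8})=o(1)$ on the ball. It is therefore a contraction.
\end{proof}

From now on $W$ is this solution, $\mathsf n$ is given by \eqref{ndef}, and $s$ is real. The third component of \eqref{trunc} says that \eqref{bg} holds exactly.

\subsection{Bounds in physical variables}

By \eqref{params} and the Cauchy--Schwarz inequality in the Fourier variable $k$, for $0\le j\le2$,
\begin{align}
\|\jx^2f\|_{L^\infty_sH^j_\xi}+\|\jx^2\sT f\|_{L^\infty_sH^j_\xi}&\lesssim R^K\|f\|_{\mc HH^j_\beta},\label{nontail}\\
\|\jx^2(1-\sT)f\|_{L^\infty_sH^j_\xi}+\|\jx^2(t\partial_t\sT)f\|_{L^\infty_sH^j_\xi}&\lesssim R^Ke^{-R^{3/4}}\|f\|_{\mc HH^j_\beta}.\label{tail}
\end{align}
In the norms on the left, $A_R$ and $t\partial_tA_R$ are $O(e^{-R^2/8})$. Since
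\[
\widehat\Theta-\Theta^0=\curl\big(A_R+(\sT-1)A^0+\sT A^1\big),
\]
we obtain
\begin{equation}\label{close}
\|\jx^2(\widehat\Theta-\Theta^0)\|_{L^\infty_sL^2_\xi}\lesssim\eps^{1/8},\qquad\|\jx^2(\widehat\Theta-\Theta^0)\|_{L^\infty_sH^1_\xi}\lesssim\mathsf n .
\end{equation}
The identity $D\Phi\,\eta=a\,\fn\eta^h+\widehat\Theta\,\partial_s\Phi$ gives
\begin{equation}\label{omegac}
\omega^c\circ\Phi=\frac\Gamma{a^2h}\big(\widehat\Theta\,\ft+\eps^{1/2}e_1\big),\qquad\|e_1\|_{L^2_{\xi,s}}\lesssim R^K,\qquad\supp e_1\subset\{r\le2R\}.
\end{equation}
We conclude that
\begin{equation}\label{physbounds}
\|\omega^c\|_{L^1}\lesssim\Gamma,\qquad\|\omega^c\|_{L^2}\lesssim\frac\Gamma\eps,\qquad\|\omega^c\|_{L^3}\lesssim\eps^{-K}\mathsf n,\qquad\|u^c\|_{L^\infty}\lesssim\frac\Gamma\eps(1+\mathsf n).
\end{equation}
The third bound uses Sobolev embedding in $\xi$. On $\Phi(\{r\le2R\})$, the last bound follows from Lemma~\ref{lem:BS}, \eqref{Theta0} and \eqref{close}. Elsewhere $u^c$ is harmonic and decays at infinity, so the maximum principle applies.

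\begin{lem}\label{lem:agmon}
The background vorticity satisfies $\|\omega^b(t)\|_{L^2(d\le2d_0)}\lesssim e^{-1/\eps(t)}$.
\end{lem}

\begin{proof}
By \eqref{bg},
\[
\partial_t\omega^b+\nabla\times\big(\omega^b\times(u^E+v')\big)=\nu\Delta\omega^b,\qquad v'=z+\chi_bu^c .
\]
Since $\|v'\|_{L^\infty}\lesssim\eps^{3/2}+\Gamma$, we have $\nu^{-1}\int_0^t\|v'\|_{L^\infty}^2\lesssim\eps t^2+\alpha^2\eps^2\lesssim1$.

Choose a smooth function $0\le\zeta\le1$ which is transported by $u^E$, vanishes on $\supp\omega^E(t)$, and equals $1$ on $\{d\le2d_0\}$ for all $t\le T$. For any $N>0$, the weighted energy estimate is
\[
\partial_t\|e^{N\zeta}\omega^b\|_{L^2}^2\lesssim\big(1+\nu N^2+\nu^{-1}\|v'\|_{L^\infty}^2\big)\|e^{N\zeta}\omega^b\|_{L^2}^2 .
\]
The initial value is $\|\omega_0^E\|_{L^2}^2$. We integrate up to time $t$ with $N=1/\eps(t)$.
\end{proof}

\subsection{The error}

\begin{prop}\label{prop:res}
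The field $u^a=u^b+u^c$ satisfies $\partial_tu^a+\bP(u^a\cdot\nabla u^a)-\nu\Delta u^a=\bP f$, where
\[
\|f(t)\|_{L^2}\lesssim\eps^{-K}e^{-R^{3/4}}\mathsf n(t).
\]
\end{prop}

\begin{proof}
Adding \eqref{bg} to the equation of Proposition~\ref{prop:eq}, we find
\[
f=f^c+\omega^c\times(z-\tilde z)+\omega^b\times(1-\chi_b)u^c .
\]
We have $\|z-\tilde z\|_{L^6}\lesssim\|(1-\chi_b)\omega^b\|_{L^2}$. So the last two terms are controlled by Lemma~\ref{lem:agmon} and \eqref{physbounds}.

Because $\mc F$ is quadratic, Proposition~\ref{prop:base} and \eqref{trunc} give
\[
t\partial_t(A,B)=\mc F(W)-\mc Q(W^1)+\mc Q(\sT W^1)+\eps^{1/2}\mc N_c(W).
\]
The right-hand side of \eqref{fc} is therefore
\begin{multline*}
(t\partial_tA_R,0)+(t\partial_t\sT)W+(\sT-1)\,t\partial_t(A,B)\\
+\big[\mc F(W)-\mc F(\widehat W)\big]+\big[\mc Q(\sT W^1)-\mc Q(W^1)\big].
\end{multline*}
Once the brackets are expanded, every term contains $A_R$, $t\partial_tA_R$, $t\partial_t\sT$ or $1-\sT$. We estimate that factor by \eqref{tail}, or by the bound on $A_R$, and any other factor by \eqref{nontail}. In a product, the velocity $U[\cdot]$ is placed in $L^\infty$ and requires the norm $\|\cdot\|_2$, while the other factor requires only $\|\cdot\|_1$. The sum is thus $O(\eps^{-K}e^{-R^{3/4}}\mathsf n)$ in $L^2_{\xi,s}$. By \eqref{params}, returning to $f^c$ costs only a further power of $\eps$.
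\end{proof}

\section{The exact solution}\label{sec:exact}

In this section we prove Theorem~\ref{thm:core}.

\subsection{Existence}

For $t_0>0$, let $u=u^a+q$ be the local strong solution of the Navier--Stokes equations with $q(t_0)=0$. Then
\[
\partial_tq+\bP(u^a\cdot\nabla q+q\cdot\nabla u^a+q\cdot\nabla q)=\nu\Delta q-\bP f .
\]
In the energy estimate, we bound the contribution of $u^E$ using its gradient. For $z+u^c$ we integrate by parts and use the viscosity. By \eqref{physbounds}, $t\nu^{-1}\|z+u^c\|_{L^\infty}^2\lesssim\alpha^2(1+\mathsf n^2)$, so
\[
t\partial_t\|q\|_{L^2}^2+\eps^2\|\nabla q\|_{L^2}^2\le C\alpha^2(1+\mathsf n^2)\|q\|_{L^2}^2+t^2\|f\|_{L^2}^2 .
\]
Multiply by $e^{R^{2/3}}$. Since $t\partial_tR^{2/3}=-\frac\rho3R^{2/3}$ and $R\ge\alpha^{10}$, this weight absorbs the term $C\alpha^2$. The term $C\alpha^2\mathsf n^2$ costs a factor $e^{C\alpha^2}$ in Gronwall's inequality. By Proposition~\ref{prop:res}, the weighted source has integral $O(e^{-R_*^{3/4}})$ with respect to $dt/t$. Hence
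\begin{equation}\label{qL2}
e^{R^{2/3}}\|q(t)\|_{L^2}^2+\int_{t_0}^te^{R^{2/3}}\eps^2\|\nabla q\|_{L^2}^2\,\frac{dt'}{t'}\le1 .
\end{equation}

The usual enstrophy estimate is
\[
\partial_t\|\nabla q\|_{L^2}^2\lesssim\nu^{-3}\big(\|\nabla u^a\|_{L^2}^4+\|\nabla q\|_{L^2}^4\big)\|\nabla q\|_{L^2}^2+\nu^{-1}\|f\|_{L^2}^2 .
\]
Here $\|\nabla u^a\|_{L^2}\lesssim\eps^{-K}$. As long as $\|\nabla q\|_{L^2}\le1$, we can integrate in time and use \eqref{qL2} to get
\begin{equation}\label{qH1}
\|\nabla q(t)\|_{L^2}^2\le C\int_{t_0}^t\eps^{-K}\big(\|\nabla q\|_{L^2}^2+\|f\|_{L^2}^2\big)\frac{dt'}{t'}\le e^{-\frac12R(t)^{2/3}} .
\end{equation}
By continuity, the solution extends to $[t_0,T_*]$ and satisfies \eqref{qL2} and \eqref{qH1} there.

These bounds do not depend on $t_0$. By the Aubin--Lions lemma, we may let $t_0\to0$ along a subsequence. The limit $u=u^a+q$ solves the Navier--Stokes equations and obeys the same bounds. It belongs to $L^\infty_{\rm loc}((0,T_*];H^1)$, so it is smooth for $t>0$.

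As $t\to0$, $z$ and $q$ tend to zero in $H^1$. By \eqref{close}, \eqref{omegac} and $\int\widehat\Theta\,d\xi=1$, we have $\omega^c\rightharpoonup\Gamma\delta_{\gamma_0}$. This proves (i).

\subsection{The vorticity}

We have $\omega-\omega^E=\omega^c+\nabla\times(z+q)$. By \eqref{Theta0}, \eqref{close} and \eqref{omegac},
\[
\|\omega^c-\Gamma\bar\omega\|_{L^2}\lesssim\big(\alpha^{-2}\log\alpha+\eps^{1/8}\big)\frac\Gamma\eps .
\]
Also $\|z+q\|_{H^1}\lesssim\eps^{3/2}\lesssim\eps^{1/2}\,\Gamma/\eps$. Since $\eps^{1/8}\le\alpha^{-2}$, this proves (ii).

On the set $\{\eps^{1/2}\le d\le2d_0\}$ we have $\omega=\omega^b+\nabla\times q$. So (iii) follows from Lemma~\ref{lem:agmon} and \eqref{qH1}.

\subsection{The velocity}

The energy estimate for $z$ gives
\[
\partial_t\|z\|_{L^2}\lesssim\|z\|_{L^2}+\nu+\|\chi_bu^c\|_{L^\infty}\|\omega^b\|_{L^2}.
\]
Hence $\|z\|_{L^2}\lesssim\Gamma$. Also $\|q\|_{L^2}\lesssim\eps^2\lesssim\Gamma$. To prove (iv), it remains to bound the divergence and the curl of $\Gamma^{-1}u^c-\bar u$ in $\dot H^{-1}$, a space which contains $L^{6/5}$.

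Differentiating $\bar u$ in unscaled tubular coordinates gives
\[
\nabla\cdot\bar u=O(1/d),\qquad\nabla\times\bar u=\chi(d/d_0)\frac G{a^2h}\ft+O(1/d),
\]
and $1/d\in L^{6/5}(\{d\le2d_0\})$. The term containing $e_1$ in \eqref{omegac} contributes $O(\eps^{1/6}R^K)=O(1)$ to the $L^{6/5}$ norm of $\Gamma^{-1}\omega^c$. What is left is the field $\chi(d/d_0)(a^2h)^{-1}(\widehat\Theta-G)\ft$. Its pairing with a test field $\psi$ is
\[
\iint\curl\widehat A\ \,\ell\,\chi(d/d_0)\,\ft\cdot(\psi\circ\Phi)\,d\xi\,ds .
\]
We integrate by parts in $\xi$. The two-dimensional Dirichlet integral is scale invariant, so the pairing is at most
\[
C\|\widehat A\|_{L^2_{\xi,s}}\big\|\nabla\big(\chi(d/d_0)\psi\big)\big\|_{L^2(\R^3)}\lesssim\|\nabla\psi\|_{L^2}.
\]
This proves (iv) and completes the proof of Theorem~\ref{thm:core}.\qed

\section{The motion of the filament}\label{sec:motion}

Fix $t$ and $\psi$ as in the statements. Extend $\psi$ to earlier times by transporting it as a $1$-form along $u^E$. Then $\int_{\gamma(t')}\psi(t')$ does not depend on $t'$, and $\psi(t')$ is supported where $\omega^E(t')=0$. The field $\varphi=\nabla\times\psi$ is divergence-free and satisfies
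\[
\partial_t\varphi+u^E\cdot\nabla\varphi=\varphi\cdot\nabla u^E .
\]
Test the equation for $u'=u-u^E$ against $\varphi$. Since $\nabla u^E$ is symmetric on the support of $\varphi$, the terms containing $u^E$ cancel. We obtain
\begin{equation}\label{weak}
\frac1\Gamma\langle\omega(t),\psi\rangle-\int_{\gamma(t)}\psi=\frac1\Gamma\int_0^t\!\!\int\big(u'\otimes u':\nabla\varphi+\nu\,u'\cdot\Delta\varphi\big)\,dx\,dt' .
\end{equation}
This identity also holds for Leray--Hopf continuations.

\begin{proof}[Proof of Theorem~\ref{thm:H}]
For $t\le T_*$, \eqref{energy} follows from Theorem~\ref{thm:core}(iv). If $T_*<T$, then $\nu T_*=\alpha^{-1/\theta}$, so
\[
\|u'(T_*)\|_{L^2}^2\lesssim\Gamma^2\log\alpha .
\]
It is essential here that $\nu T_*$ is only polynomially small in $\alpha$. For $t\ge T_*$, the relative energy inequality reads
\[
\|u'(t)\|_{L^2}^2\le\|u'(T_*)\|_{L^2}^2+2\int_{T_*}^t\Big(\|\nabla u^E\|_{L^\infty}\|u'\|_{L^2}^2+\nu\|\Delta u^E\|_{L^2}\|u'\|_{L^2}\Big)dt' .
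\]
Since $\nu\le\Gamma$, Gronwall's inequality gives \eqref{energy}. Inserting \eqref{energy} in \eqref{weak} gives \eqref{helm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LIA}]
For $\eps\le d\le d_0$, the field $\bar u$ is azimuthal and has size $(2\pi d)^{-1}$, up to a Gaussian correction. Integrating over cross-sections and using $\nabla\cdot\varphi=0$,
\[
\int\bar u\otimes\bar u:\nabla\varphi\,dx=\frac{\log(1/\eps)}{4\pi}\int_\T(I-\ft\otimes\ft):\nabla\varphi\ \ell\,ds+O(1)=\frac{\log(1/\eps)}{4\pi}\int_\T\fk\cdot\varphi\ \ell\,ds+O(1).
\]
By Theorem~\ref{thm:core}(iv), replacing $\bar u$ by $\Gamma^{-1}u'$ changes the left-hand side by $O(\sqrt{\log(1/\eps)})$. Since $\log t$ is integrable and $\nu\le\Gamma$, the right-hand side of \eqref{weak} equals
\[
\frac\Gamma{8\pi}\log\frac1\nu\int_0^t\!\!\int_\T\fk\cdot\varphi\ \ell\,ds\,dt'+O\big(\Gamma\sqrt{\log(1/\nu)}\big).
\]

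On the other hand, the first variation of $\int_\gamma\psi$ in the direction $Y$ is $\int_\T\det(\varphi,Y,\partial_s\gamma)\,ds$. The vectors $\varphi(t,\gamma)$ and $\partial_s\gamma$ solve $\dot X=\nabla u^E\,X$, and $\nabla u^E$ is traceless. Hence
\[
\frac d{dt}\int_\T\det(\varphi,Y,\partial_s\gamma)\,ds=\int_\T\det(\varphi,\ft\times\fk,\ell\ft)\,ds=\int_\T\fk\cdot\varphi\ \ell\,ds .
\]
The second-order term in the expansion of $\int_{\gamma^\nu}\psi$ is $O(\Gamma^2\log^2\nu)=O(\Gamma)$. This completes the proof.
\end{proof}

\appendix

\section{The Biot--Savart law in moving coordinates}

\begin{lem}\label{lem:BS}
For $|\xi|\le2R$, the function $u^c\circ\Phi$ extends holomorphically to $|\Im s|\le\sigma$, and
\[
\Big|\frac a\Gamma\,u^c\circ\Phi-\fn U[\widehat\Theta]\Big|\lesssim\eps^{1/2}R^K(1+\|W\|_2).
\]
\end{lem}

\begin{proof}
For $X\in\mathbb C^3$ with $\Re(X\cdot X)>0$, let $\mc K(X)=(X\cdot X)^{-3/2}X$, where the dot product is bilinear. For real $s$,
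\[
u^c(\Phi(\xi,s))=\frac\Gamma{4\pi}\int_{|\xi'|\le2R}\int_{-\pi}^\pi(D\Phi\,\eta)(\xi',s+y)\times\mc K(X)\,dy\,d\xi',\qquad X=\Phi(\xi,s)-\Phi(\xi',s+y).
\]
Now let $s$ be complex and keep $y$ real. Put
\[
X_0=a\,\fn(\xi-\xi')-\ell y\,\ft,\qquad\delta=\eps|\xi-\xi'|+|y|,
\]
with all coefficients evaluated at $s$. Then $X_0\cdot X_0=a^2|\xi-\xi'|^2+\ell^2y^2$ has real part $\gtrsim\delta^2$, and $|X-X_0|\lesssim|y|(|y|+\eps R)$.

If $|y|$ is smaller than a suitable constant, it follows that $\Re(X'\cdot X')\gtrsim\delta^2$ for all $X'$ on the segment from $X_0$ to $X$. For the other values of $y$ we have $\Re(X\cdot X)\gtrsim1$, because $\gamma$ is embedded and $\sigma$ and $\eps R$ are small. So the integral defines a holomorphic extension, and
\[
|\mc K(X)|\lesssim\delta^{-2},\qquad|\mc K(X)-\mc K(X_0)|\lesssim(|y|+\eps R)\,\delta^{-2}.
\]
Let $H(\xi')=\sup_{|\Im s|\le\sigma}(|\eta|+|\partial_s\widehat\Theta|)$. Then
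\[
\big|(D\Phi\,\eta)(\xi',s+y)-\ell\ft\,\widehat\Theta(\xi',s)\big|\lesssim(|y|+\eps R)H(\xi').
\]
For the main term, an explicit integration gives
\[
\int_{-\pi}^\pi\ell\ft\times\mc K(X_0)\,dy=\frac{2\,\fn(\xi-\xi')^\perp}{a|\xi-\xi'|^2}+O(\eps R).
\]
Integrating the errors in $y$ and using $\log(1/\eps)\lesssim R$, we obtain
\begin{align*}
\Big|\frac1\Gamma u^c\circ\Phi-\frac1a\fn U[\widehat\Theta]\Big|&\lesssim\int_{|\xi'|\le2R}\Big(\log\Big(2+\frac1{\eps|\xi-\xi'|}\Big)+\frac R{|\xi-\xi'|}\Big)H(\xi')\,d\xi'\\
&\lesssim R^K\|H\|_{L^4}.
\end{align*}
Finally, $\eta$ contains only frequencies $|k|\le2R^3$. Summing over $k$ and using $H^1\subset L^4$ gives $\|H\|_{L^4}\lesssim\eps^{-1/2}R^K(1+\|W\|_2)$. Multiplying by $|a|\approx\eps$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BGH} J. Bedrossian, P. Germain and B. Harrop-Griffiths, \emph{Vortex filament solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. 76 (2023); arXiv:1809.04109.

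\bibitem{Bu} J. M. Burgers, \emph{A mathematical model illustrating the theory of turbulence}, Adv. Appl. Mech. 1 (1948).

\bibitem{CT} A. J. Callegari and L. Ting, \emph{Motion of a curved vortex filament with decaying vortical core and axial velocity}, SIAM J. Appl. Math. 35 (1978).

\bibitem{DR} L. S. Da Rios, \emph{Sul moto d'un liquido indefinito con un filetto vorticoso di forma qualunque}, Rend. Circ. Mat. Palermo 22 (1906).

\bibitem{DG} M. Donati and Th. Gallay, \emph{Fast relaxation of a viscous vortex in an external flow}, arXiv:2503.20643.

\bibitem{FIV} M. A. Fontelos, M. Ispizua and L. Vega, \emph{Evolution of viscous vortex filaments and soliton-type propagation}, arXiv:2607.21439.

\bibitem{FV} M. A. Fontelos and L. Vega, \emph{Evolution of viscous vortex filaments and desingularization of the Biot--Savart integral}, arXiv:2311.12246.

\bibitem{Ga} Th. Gallay, \emph{Interaction of vortices in weakly viscous planar flows}, Arch. Ration. Mech. Anal. 200 (2011); arXiv:0908.2518.

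\bibitem{GM} Th. Gallay and Y. Maekawa, \emph{Three-dimensional stability of Burgers vortices}, Comm. Math. Phys. 302 (2011).

\bibitem{GS} Th. Gallay and V. \v Sver\'ak, \emph{Vanishing viscosity limit for axisymmetric vortex rings}, Invent. Math. 237 (2024); arXiv:2301.01092.

\bibitem{GW1} Th. Gallay and C. E. Wayne, \emph{Global stability of vortex solutions of the two-dimensional Navier--Stokes equation}, Comm. Math. Phys. 255 (2005).

\bibitem{GW2} Th. Gallay and C. E. Wayne, \emph{Existence and stability of asymmetric Burgers vortices}, J. Math. Fluid Mech. 9 (2007).

\bibitem{GiM} Y. Giga and T. Miyakawa, \emph{Navier--Stokes flow in $\R^3$ with measures as initial vorticity and Morrey spaces}, Comm. Partial Differential Equations 14 (1989).

\bibitem{JS} R. L. Jerrard and C. Seis, \emph{On the vortex filament conjecture for Euler flows}, Arch. Ration. Mech. Anal. 224 (2017).

\bibitem{Lu} T. S. Lundgren, \emph{Strained spiral vortex model for turbulent fine structure}, Phys. Fluids 25 (1982).

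\bibitem{MKO} H. K. Moffatt, S. Kida and K. Ohkitani, \emph{Stretched vortices -- the sinews of turbulence; large-Reynolds-number asymptotics}, J. Fluid Mech. 259 (1994).

\bibitem{Ne} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).

\bibitem{NN} Toan T. Nguyen and Trinh T. Nguyen, \emph{The inviscid limit of Navier--Stokes equations for vortex-wave data on $\R^2$}, SIAM J. Math. Anal. 51 (2019); arXiv:1902.08101.

\bibitem{Ng} Trinh T. Nguyen, \emph{Global-in-time inviscid limit of the Navier--Stokes equations for vortex-wave data}, arXiv:2609.32233.

\bibitem{Os} V. I. Oseledets, \emph{On a new way of writing the Navier--Stokes equation. The Hamiltonian formalism}, Russian Math. Surveys 44 (1989).

\bibitem{SC} M. Sammartino and R. E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II}, Comm. Math. Phys. 192 (1998).

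\end{thebibliography}
\end{document}
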